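# The discrete homotopy hypothesis is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** The discrete homotopy hypothesis predicts that graphs, localized at the weak equivalences of A-homotopy theory, model all homotopy types. We disprove it. A simply connected finite complex that is a homotopy retract of the cubical nerve of a graph must be contractible. In particular, no graph, finite or infinite, models a sphere of dimension at least two. It follows that every finite simply connected graph that is not weakly contractible has nonzero discrete homology in infinitely many degrees.

## 1. Introduction

A *graph* is a set with a reflexive symmetric relation $\sim$, and a *graph map* is a function preserving $\sim$. Graphs may be infinite. Discrete homotopy theory [BKLW, BBLL] assigns to a pointed graph $G$ homotopy groups $A_n(G)$. Let $NG$ be the geometric realization of the cubical set whose $n$-cubes are the graph maps from the $n$-dimensional hypercube graph to $G$. Carranza and Kapulkin [CK1] proved that $A_n(G)\cong\pi_n(NG)$. The homology of $NG$ is the discrete cubical homology $H_*(G)$.

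The *discrete homotopy hypothesis* (see [KM, CK2]) asserts that $N$ induces an equivalence from graphs, localized at the maps inducing isomorphisms on all $A_n$, to the homotopy theory of spaces. It is a central open problem of the subject. The best previous results all support it:

- Kapulkin and Mavinkurve [KM] proved it for 1-types.
- Carranza and Kapulkin [CK2] proved it for $n$-types, for every finite $n$.
- Eldridge, Ivanov, Xu, Yau and Zhang [EIXYZ] proved the full analogue for directed graphs.
- Wille [W] realized every Eilenberg–Mac Lane space, and every sequence of homotopy groups, by a graph.

We show that the hypothesis fails.

**Theorem A.** *Let $X$ be a simply connected finite CW complex. If $X$ is a homotopy retract of $NG$ for some graph $G$, then $X$ is contractible. In particular, no graph has $NG\simeq S^n$ with $n\ge2$, and the discrete homotopy hypothesis is false.*

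Neither assumption on $X$ can be dropped, since $S^1$ and $K(\mathbb Z,2)$ are realized by graphs.

**Corollary B.** *Let $G$ be a finite connected graph with $A_1(G)=0$. Then either $NG$ is contractible, or $H_n(G)\neq0$ for infinitely many $n$.*

For example, this applies to the ten-vertex Greene sphere, which is simply connected and has $H_2\ne0$. Its homology had been determined only in low degrees, by machine computation (see [BGJW] and the introduction of [CK2]).

Both results come from a general obstruction. A *$p$-torsion complex* is a finite connected pointed complex whose reduced integral homology is a finite $p$-group. Given $v\colon\Sigma^dM\to M$, we write $v$ also for its suspensions, and $v^n\colon \Sigma^{nd}M\to M$ for its iterates.

**Theorem C.** *Let $p$ be a prime, $M$ a $p$-torsion complex, and $v\colon\Sigma^dM\to M$ a pointed map with $d\geq1$. Let $G$ be a graph and $X$ a finite-dimensional CW complex. For any maps $M\xrightarrow{\alpha}NG\xrightarrow{r}X$, the composite $r\alpha v^n$ is null-homotopic for large $n$.*

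### Method

Our use of bipartite doubles resembles a construction in Matsushita's comparison of graphs with $\mathbb Z_2$-spaces [Ma], which builds on [Cs, DS]. There one subdivides a complex and applies the left adjoint $A_{K_2}$ of the singular box complex functor. This turns continuous maps into graph maps, and the fineness required does not depend on the dimension. On a free complex $\mathbb Z_2\times K$, the functor $A_{K_2}$ gives the bipartite double $K^\pm$ of the reflexive 1-skeleton of $K$.

The bipartite double of a finely subdivided plane maps to the square grid. Hence every slowly varying function from a bipartite graph to the plane can be rounded to a graph map, even on a cube of huge dimension. In Section 3 we use this to produce null-homotopies in $NG$ from contractible bipartite graphs with a finite group action. Miller's theorem then removes the group action. Section 4 reduces the general problem to the planar one. Sections 5 and 6 show that high iterates of $v$ are subject to such null-homotopies.

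## 2. Preliminaries

### Conventions

Spaces are compactly generated. Finite complexes are realized as polyhedra in Euclidean space with the induced metric, and products carry the maximum metric. PL maps between them are Lipschitz. A map that sends a subpolyhedron to the base vertex is homotopic, relative to that subpolyhedron, to a PL map.

By the Freudenthal theorem, finitely many stable maps between finite complexes, and finitely many relations among them, are realized after enough suspensions. We move even-dimensional spheres past other smash factors without comment.

### Nerves

In the box product $G\,\square\,H$, two pairs are related if they agree in one coordinate and are related in the other. We write $\mathbb Z^n$ for the box power of the infinite path. Products of cubes give a natural associative map
$$\mu\colon NG\times NH\to N(G\,\square\,H).$$
Therefore pointwise related graph maps induce homotopic maps of nerves.

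It follows that a finite box product of finite paths and complete bipartite graphs has contractible nerve, by contracting one factor at a time. For a complete bipartite graph, fix an edge and send every vertex to the endpoint of that edge on the opposite side. This map is pointwise related both to the identity and to a constant map.

Let $e_1\colon\mathbb R\to N\mathbb Z$ run through the edges $(i,i+1)$, and let $e_n\colon\mathbb R^n\to N\mathbb Z^n$ be its $n$-fold product under $\mu$. The group $A_n(G,o)$ consists of the graph maps $f\colon\mathbb Z^n\to G$ equal to $o$ outside a finite set, modulo graph homotopies of the same kind. The theorem of [CK1] gives an isomorphism
$$A_n(G,o)\xrightarrow{\ \cong\ }\pi_n(NG,o),\qquad [f]\mapsto[Nf\circ e_n].\tag{2.1}$$

To match this formula with [CK1], recall that there $f$ is viewed as a single cube of a Kan complex $N_\infty G$ equivalent to the nerve. Both that cube and $Nf\circ e_n$ arise by applying $f$ to a map from a solid cube to $|N_\infty(\{-m,\dots,m\}^n)|$ that sends each face into the nerve of the corresponding face. These nerves are contractible, so the two classes agree.

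For a finite set $I$, let $H^I$ be the categorical power of a graph $H$, in which tuples are related if they are related in every coordinate. By definition $A_n(H^I)=A_n(H)^I$. Hence
$$N(H^I)\to(NH)^I\ \text{ is a weak equivalence.}\tag{2.2}$$

### Results from homotopy theory

Theorem C uses the following three results.

**(M)** Miller [Mi]. If $\Gamma$ is a finite group and $X$ is a finite-dimensional CW complex, then $X\to\operatorname{Map}(B\Gamma,X)$ is a weak equivalence.

**(KP)** Kahn–Priddy [KP]. Let $C=\mathbb Z/p$. Identify $\Sigma^\infty BC$ with the fibre of the collapse map $\Sigma^\infty BC_+\to\mathbb S$, and let $\operatorname{tr}\colon\Sigma^\infty BC\to\mathbb S$ be the restriction of the transfer. Then $\Omega^\infty\Sigma^\infty BC\to\Omega^\infty_0\mathbb S$ has a homotopy section after localization at $p$. Consequently every stable map from a $p$-torsion complex to $\mathbb S$ factors through $\operatorname{tr}$.

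**(BF)** Bousfield–Friedlander [BF, Theorem B.4]. The homotopy colimit $\|-\|$ of simplicial pointed spaces preserves levelwise homotopy fibre sequences of connected spaces.

We also need two standard lemmas.

**Lemma 2.1.** *A pointed map from a smash product of finitely many connected finite complexes is null-homotopic if its pullback to the Cartesian product is null-homotopic.*

*Proof.* A freely null-homotopic pointed map is null-homotopic as a pointed map. Let $W$ be the fat wedge in the product $\Pi$. The map $\Sigma W\to\Sigma\Pi$ has a left homotopy inverse. So in the exact sequence
$$[\Sigma\Pi,X]\to[\Sigma W,X]\to[\Pi/W,X]\to[\Pi,X]$$
the first map is onto, and the last map has trivial kernel. ∎

Let a finite group $\Gamma$ act on a finite simplicial complex $K$. A *system* $\mathcal C$ assigns a space to each simplex $\Delta$, and functorially assigns a map $\mathcal C(\Delta')\to\mathcal C(\Delta)$ to each $\gamma\in\Gamma$ with $\gamma\Delta'\subseteq\Delta$. A *section* is a natural family of maps $E\Gamma\times\Delta\to\mathcal C(\Delta)$. A section of the constant system with value $X$ is thus a map $E\Gamma\times_\Gamma|K|\to X$.

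**Lemma 2.2.** *A map of systems that is a weak equivalence on every simplex induces a bijection on homotopy classes of sections. In particular, a system of contractible spaces has a section, unique up to homotopy.*

*Proof.* The group freely permutes the cells $e\times\Delta$ of $E\Gamma\times|K|$. A section is built in order of dimension: for one cell $e\times\Delta$ in each orbit, one extends a map to $\mathcal C(\Delta)$ that is already given on the boundary. Homotopies are built in the same way. So the usual cell-by-cell lifting of maps and homotopies along a weak equivalence applies. ∎

## 3. Null-homotopies from bipartite graphs

Let $\Gamma$ be a finite group. A finite graph $Q$ with a $\Gamma$-action is *admissible* if $NQ$ is contractible and there is a $\Gamma$-invariant parity function $q\mapsto|q|\in\mathbb Z/2$ that takes different values on distinct related vertices.

**Definition 3.1.** Let $P$ be a compact polyhedron with a simplicial $\Gamma$-action, $Y$ a pointed finite complex, and $F_0\colon P\to Y$ a $\Gamma$-invariant map. An *$\varepsilon$-contraction* of $F_0$ consists of an admissible graph $Q$ and a continuous $\Gamma$-invariant map
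$$F\colon Q\times P\times[0,1]\to Y,$$
where $Q$ is regarded as a discrete set and $\Gamma$ acts diagonally, such that:

1. $F(q,-,0)=F_0$ and $F(q,-,1)=*$ for every $q$;
2. $F(q,-,-)$ and $F(q',-,-)$ are uniformly within distance $\varepsilon$ whenever $q\sim q'$.

Write $S^2=\mathbb R^2\cup\{\infty\}$. For a finite complex $T$, the space $S^2\wedge T_+$ is the one-point compactification of $\mathbb R^2\times T$.

**Definition 3.2.** Let $Y$ and $S$ be pointed finite complexes. A pointed map $\psi\colon Y\wedge S\to S^2\wedge T_+$ is *planar along $Y$* if for every $\sigma\in S$ there is a finite set $T'\subseteq T$ with $\psi(Y,\sigma)\subseteq S^2\wedge T'_+$.

**Proposition 3.3.** *Let $T$ be a connected pointed finite complex, let $\alpha\colon S^2\wedge T\to(NG,o)$ be a pointed map, and let $\bar\alpha$ be its pullback to $S^2\wedge T_+$. Let $\psi\colon Y\wedge S\to S^2\wedge T_+$ be planar along $Y$, and let $r\colon NG\to X$ be a map to a finite-dimensional CW complex.*

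*There is an $\varepsilon>0$ with the following property. For all $\Gamma$ and $P$, if $F_0\colon P\to Y$ has an $\varepsilon$-contraction, then*
$$r\bar\alpha\psi(F_0\times1)\colon(P/\Gamma)\times S\to X$$
*is null-homotopic.*

*Proof.* **Step 1: a grid form of $\alpha$.** Let $\Lambda_m$ be the graph of graph maps $\mathbb Z^2\to G$ equal to $o$ outside $(-m,m)^2$, with the pointwise relation. Evaluation is a graph map $\mathrm{ev}\colon\mathbb Z^2\,\square\,\Lambda_m\to G$. The maps $N\mathrm{ev}\circ\mu\circ(e_2\times1)$ define a pointed map
$$N\Big(\bigcup_m\Lambda_m\Big)\to\Omega^2NG.$$
By (2.1), its effect on $\pi_n$ for $n\ge1$ is the tautological bijection $A_n(\bigcup_m\Lambda_m)=A_{n+2}(G)$. So it is a weak equivalence on base components.

Since $T$ is connected and compact, the adjoint of $\alpha$ lifts up to homotopy to a map $\phi\colon T\to N\Lambda_m$ for some $m$. Fix this $m$ and put $\Lambda=\Lambda_m$. We may assume that
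$$\bar\alpha(x,t)=N\mathrm{ev}\big(\mu(e_2(x),\phi(t))\big).\tag{3.1}$$

**Step 2: rounding.** Use the coordinates $(x_1+x_2,\,x_1-x_2)$ on $\mathbb R^2$. In these coordinates the norm $\|\cdot\|_1$ becomes the maximum norm. The grid $\mathbb Z^2$ becomes the set of pairs of integers of equal parity, with edges $(\pm1,\pm1)$.

For $\nu\in\mathbb Z/2$, define $\rho(x,\nu)\in\mathbb Z^2$ by replacing each of these two coordinates $u$ by the integer of parity $\nu$ in $(u-1,u+1]$. Then $\|\rho(x,\nu)-x\|_1\le1$, and
$$\|x-x'\|_1\le1\quad\Longrightarrow\quad\rho(x,\nu)\sim\rho(x',\nu+1).\tag{3.2}$$
Indeed, in each coordinate the difference is an odd integer of absolute value less than $3$. We now return to the usual coordinates.

**Step 3: the choice of $\varepsilon$.** Put $B=[-m-2,m+2]^2$. The $S^2$-coordinate of $\psi$ is uniformly continuous, and nearby points of $Y$ are joined by paths of small diameter. For fixed $\sigma$, planarity forces the $T$-coordinate to be constant along any path in $Y$ on which it is defined. So we can choose $\varepsilon$ such that, whenever $\operatorname{dist}(y,y')\le\varepsilon$,
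$$\psi(y,\sigma)=(x,t),\ x\in B\quad\Longrightarrow\quad\psi(y',\sigma)=(x',t),\ \|x-x'\|_1\le1.\tag{3.3}$$

Let $(Q,F)$ be an $\varepsilon$-contraction of $F_0$. For $w=(w_0,\sigma,\tau)\in P\times S\times[0,1]$ write
$$\psi(F(q,w_0,\tau),\sigma)=(x(q,w),t(q,w)).$$
At the basepoint, $x=\infty$ and $t$ is undefined. Choose a $\Gamma$-invariant triangulation $K$ of $P\times S\times[0,1]$ in which the two ends are subcomplexes $K_0$ and $K_1$. Take it so fine that whenever $x(q,\Delta)$ meets $B$, it lies in $\mathbb R^2$ and has $\|\cdot\|_1$-diameter at most $1$.

Let $O(\Delta)$ be the induced subgraph of $Q$ on the vertices $q$ with $x(q,\Delta)\subseteq B$. Then
$$q\notin O(\Delta)\quad\Longrightarrow\quad x(q,\Delta)\cap[-m-1,m+1]^2=\emptyset.\tag{3.4}$$
Let $I(\Delta)$ be the set of components $[q]$ of $O(\Delta)$. If $\Delta'\subseteq\Delta$, then $O(\Delta)\subseteq O(\Delta')$. This gives a graph map $\Lambda^{I(\Delta')}\to\Lambda^{I(\Delta)}$.

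**Step 4: graph maps.** Let $\Delta^\pm$ be the complete bipartite graph on the pairs $(w,\nu)$, where $w$ is a vertex of $\Delta$ and $\nu\in\mathbb Z/2$ specifies the side. Define
$$\Phi_\Delta\colon Q\,\square\,\Delta^\pm\,\square\,\Lambda^{I(\Delta)}\to G$$
by
$$\Phi_\Delta(q,w,\nu,\mathbf h)=\begin{cases}\mathbf h_{[q]}\big(\rho(x(q,w),\nu+|q|)\big)&q\in O(\Delta),\\ o&q\notin O(\Delta).\end{cases}$$

We check that this is a graph map. Edges in the last factor are preserved by the definition of $\Lambda$. Edges in $\Delta^\pm$ are preserved by (3.2).

Now let $q\sim q'$ be distinct, with $q\in O(\Delta)$. By (3.3) and (3.2), the points $\rho(x(q,w),\nu+|q|)$ and $\rho(x(q',w),\nu+|q'|)$ are defined and adjacent. If $q'\in O(\Delta)$, then $[q]=[q']$ and the edge is preserved. Otherwise the second point lies outside $(-m,m)^2$ by (3.4). So $\mathbf h_{[q]}$ sends it to $o$, and the edge is again preserved. Edges with both ends outside $O(\Delta)$ go to $o$.

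The maps $\Phi_\Delta$ are compatible with the action of $\Gamma$. They are also compatible with face inclusions $\Delta'\subseteq\Delta$: for $q\in O(\Delta')\setminus O(\Delta)$, both formulas give $o$, by (3.4).

**Step 5: the homotopy.** The spaces $N(Q\,\square\,\Delta^\pm)$ are contractible, so their system has a section $\beta$.

By (3.3), for $w\in\Delta$ the point $t(q,w)$ depends only on the component of $q$ in $O(\Delta)$. Thus $w\mapsto(\phi(t(q,w)))_{[q]}$ is a section of the system $(N\Lambda)^{I(\Delta)}$. By (2.2) and Lemma 2.2, it lifts up to homotopy to a section $\beta'$ of the system $N(\Lambda^{I(\Delta)})$.

The maps $N\Phi_\Delta\circ\mu\circ(\beta_\Delta,\beta'_\Delta)$ glue to a map
$$\mathcal H\colon E\Gamma\times_\Gamma|K|\to NG.$$
Over $K_1$ every $O(\Delta)$ is empty, so $\mathcal H$ is constant there.

**Step 6: the other end.** Over $K_0$, the functions $x$ and $t$ do not depend on $q$. We claim that there $\mathcal H$ is homotopic to $\bar\alpha(x,t)=\bar\alpha\psi(F_0\times1)$.

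Let $K'\subseteq K_0$ be the subcomplex of simplices with $x(\Delta)\subseteq B$. On the other simplices of $K_0$, both maps are constant at $o$.

For $\Delta\in K'$ we have $O(\Delta)=Q$, so $I(\Delta)$ is a point. Let $J(\Delta)\subset\mathbb Z^2$ be the grid graph of the smallest integer rectangle containing the closed $\|\cdot\|_\infty$-neighbourhood of radius $1$ of $x(\Delta)$. The rounding formula defines a graph map $\rho_\Delta\colon Q\,\square\,\Delta^\pm\to J(\Delta)$, and over $\Delta$ we have
$$\mathcal H=N\mathrm{ev}\circ\mu\circ(N\rho_\Delta\circ\beta_\Delta,\ \beta'_\Delta).$$

The sections $N\rho_\Delta\circ\beta_\Delta$ and $e_2\circ x$ of the contractible system $NJ(\Delta)$ are homotopic. The section $\beta'$ is homotopic to $\phi\circ t$ by construction. By (3.1), these give the desired homotopy over $K'$.

Suppose that $\Delta\in K'$ is a face of a simplex of $K_0$ not in $K'$. Then $x(\Delta)$ lies within distance $1$ of a single point outside $B$. So $J(\Delta)$ misses $(-m,m)^2$, and the homotopy is constant at $o$ over $\Delta$. It therefore extends by the constant homotopy to all of $K_0$. This proves the claim.

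**Step 7: descent.** We have shown that $\bar\alpha\psi(F_0\times1)$ is null-homotopic on $E\Gamma\times_\Gamma(P\times S)$. For any finite $\Gamma$-CW complex $P'$, the map
$$\operatorname{Map}(P'/\Gamma,X)\to\operatorname{Map}(E\Gamma\times_\Gamma P',X)$$
is a weak equivalence. For an orbit this is (M), and the general case follows by induction on equivariant cells. Taking $P'=P\times S$ completes the proof. ∎

## 4. Planar representatives

The next argument is modelled on the proof that the Bousfield–Kuhn functor preserves geometric realizations [EHMM].

**Lemma 4.1.** *Let $Y$ and $T$ be finite complexes, with $Y$ pointed. Let $v\colon\Sigma^dY\to Y$ and $\iota\colon Y\to S^2\wedge T_+$ be pointed maps, with $d\geq1$. For large $n$, the map $\iota v^n\colon Y\wedge S^{nd}\to S^2\wedge T_+$ is homotopic to a map that is planar along $Y$.*

*Proof.* Write $T=|T_\bullet|$ with each $T_k$ a finite set, and put $W_k=S^2\wedge(T_k)_+$. Then $W:=S^2\wedge T_+=|W_\bullet|\simeq\|W_\bullet\|$.

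For a simply connected pointed space $E$, let $\mathcal FE$ be the homotopy fibre of the Hurewicz map $E\to\widetilde{\mathbb Z}[E]$. By the Hurewicz theorem, $\mathcal F$ raises connectivity by at least one. The functor $\widetilde{\mathbb Z}[-]$ commutes with realization, so by (BF) the functor $\mathcal F$ does too. Hence $\|\mathcal F^iW_\bullet\|\simeq\mathcal F^iW$ for all $i$.

Take $i=\dim Y$. All the spaces $\mathcal F^iW_k$ are $(\dim Y+1)$-connected. So the natural map
$$\|\operatorname{Map}_*(Y,\mathcal F^iW_\bullet)\|\to\operatorname{Map}_*(Y,\mathcal F^iW)\tag{4.1}$$
is a weak equivalence. Indeed, (BF) applied to path fibrations proves this for spheres of dimension at most $\dim Y$. Then (BF) and induction on cells prove it for $Y$.

For large $n$, the map $\iota v^n$ lifts to $\mathcal F^iW$. To see this, consider any map $f\colon\Sigma^{ld}Y\to E$ with $E$ simply connected. For dimension reasons, a high iterate of $v$ is zero on reduced cohomology with all coefficients. Since $\widetilde{\mathbb Z}[E]$ is a product of Eilenberg–Mac Lane spaces, the composite of $f$ with that iterate lifts to $\mathcal FE$. Apply this $i$ times.

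By (4.1) and naturality, the class of $\iota v^n$ in $\pi_{nd}\operatorname{Map}_*(Y,W)$ comes from $\|\operatorname{Map}_*(Y,W_\bullet)\|$, which we model by the fat realization. A point $(f,u)\in\operatorname{Map}_*(Y,W_k)\times\Delta^k$ goes to the map $y\mapsto[f(y),u]$. Its image lies in $S^2\wedge T'_+$, where $T'=\{[t,u]:t\in T_k\}$ is finite. ∎

## 5. Two lemmas on self-maps

### Factoring through the transfer

Let $C=\mathbb Z/p$. Let $U_0$ be the space of real functions on $C$ with sum zero, with the action $(c\xi)(c')=\xi(c'+c)$. Since $p$ is prime, this action is free away from $0$.

Fix $k\geq1$, and put $U=U_0^k$ and $U'=U\oplus U_0$. Suppose that $d\ge\dim U'$, and regard $U'$ as a subspace of $\mathbb R^d$. Choose $\delta>0$ with $|u-cu|\ge2\delta$ for all unit vectors $u\in U'$ and all $c\ne0$. Choose a Lipschitz map $\pi\colon\mathbb R^d\to S^d$ of degree one that equals $*$ outside the open $\delta$-ball.

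Let $Z$ be the one-point compactification of $U\times\mathbb R^{d-1}$, where $C$ acts trivially on the second factor, and put $\bar Z=Z/C$. Define $g\colon Z\times U_0\to S^d$ by
$$g((u,y),\xi)=\pi\Big((\log|u'|,\,y)-\frac{u'}{|u'|}\Big),\qquad u'=(u,\xi).$$
Set $g=*$ when $u'=0$ and at the point $\infty\in Z$. The support of $g$ is a compact subset of $(U'\setminus0)\times\mathbb R^{d-1}$. Together with the choice of $\delta$, this gives three properties.

- **(G1)** The map $g$ is continuous, and it is Lipschitz in $\xi$ uniformly in $z\in Z$.
- **(G2)** There is a constant $D$ such that $g(z,\xi)\neq*$ implies $\max\xi-\min\xi\le D$.
- **(G3)** For each $(z,\xi)$, at most one $c\in C$ has $g(cz,c\xi)\ne*$.

Define $\kappa\colon\bar Z\to S^d$ by letting $\kappa(z)$ be the value different from $*$ among the $g(cz,0)$, or $*$ if there is none.

The following use of the Kahn–Priddy theorem is in the spirit of [CM].

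**Lemma 5.1.** *Let $v\colon\Sigma^dM\to M$ be a self-map of a $p$-torsion complex, with $d\ge1$. After replacing $v$ by an iterate, we may assume that $d$ is even and that, for some $k$ with $\dim U'\le d$, the following holds. For every sufficiently high suspension $M'$ of $M$ and every $s\ge1$, the map $v^s\colon\Sigma^{2ds}M'\to\Sigma^{ds}M'$ factors up to homotopy through*
$$\kappa^{\wedge s}\wedge1\colon\bar Z^{\wedge s}\wedge M'\to\Sigma^{ds}M'.$$

*Proof.* We first identify $\kappa$ stably. Let $L=S(U)/C$, where $S(U)$ is the unit sphere. The coordinates $(u/|u|;\log|u|,y)$ identify $\bar Z/Z^C$ with $L_+\wedge S^d$, and $\kappa$ is the composite
$$\bar Z\to L_+\wedge S^d\to S^d.$$
By the formula for $g$, the second map is the Pontryagin–Thom collapse that defines the transfer of the covering $S(U)\to L$, followed by $S(U)_+\to S^0$.

The space $\bar Z$ is the $(d-1)$-fold suspension of the cofibre of $L_+\to S^0$, and the first map is the connecting map. So $\Sigma^{-d}\Sigma^\infty\bar Z$ is the fibre of $\Sigma^\infty L_+\to\mathbb S$, and $\kappa$ is stably the $d$-fold suspension of $\operatorname{tr}|_L$. As $k$ grows, the spaces $L$ exhaust $BC$.

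Let $M^\vee$ be the Spanier–Whitehead dual of $M$. For large $n$, the spectrum $\Sigma^{nd}M\wedge M^\vee$ is the suspension spectrum of a $p$-torsion complex. By (KP), the adjoint $\Sigma^{nd}M\wedge M^\vee\to\mathbb S$ of $v^n$ factors through $\operatorname{tr}$. By compactness it factors through $\operatorname{tr}|_L$ for some $k$. Thus $v^n$, and hence every higher iterate, factors stably through $\operatorname{tr}\wedge1\colon L\wedge M\to M$.

Replace $v$ by such an iterate with $d$ even and $d\ge\dim U'$. For every sufficiently high suspension $M'$, we obtain a map of spaces
$$\ell\colon\Sigma^{2d}M'\to\bar Z\wedge M',\qquad(\kappa\wedge1)\ell\simeq v.$$
This is the case $s=1$. If $\ell_s$ is a lift for $s$, then
$$(\kappa^{\wedge(s+1)}\wedge1)(1_{\bar Z}\wedge\ell_s)\simeq\kappa\wedge v^s=(1_{S^d}\wedge v^s)(\kappa\wedge1).$$
Precomposing with $\Sigma^{2ds}\ell$ gives $v^{s+1}$, which completes the induction. ∎

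### Iterates with small Lipschitz constants

**Lemma 5.2.** *Let $v\colon\Sigma^dM\to M$ be a self-map of a pointed finite complex, with $d>0$ even. There is an integer $j\ge1$ such that every sufficiently high suspension $M'$ of $M$ has the following property. For some constant $c_0$ and every positive multiple $s$ of $j$, the iterate $v^s$ is homotopic to a pointed map $v_s\colon(S^d)^{\wedge s}\wedge M'\to M'$ with*
$$\operatorname{dist}\big(v_s(b_1,\dots,b_s,y),\,v_s(b'_1,\dots,b'_s,y)\big)\le c_0\,(4/3)^s\max_i\operatorname{dist}(b_i,b_i').$$

*Proof.* The endomorphism spectrum $M^\vee\wedge M$ has a unit, an evaluation map, and a self-map given by composition with $v$. We realize these unstably. After suspending $M$, we obtain an even number $e$, a finite complex $R$, and maps
$$u\colon S^e\to R,\qquad\theta\colon S^d\wedge R\to R,\qquad E\colon R\wedge M\to S^e\wedge M$$
with $E(u\wedge1)\simeq1$ and $E(\theta\wedge1)\simeq v\circ\Sigma^dE$. We may assume that $\theta$ is PL on $S^d\times R$, and hence $\lambda$-Lipschitz for some $\lambda\ge1$.

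Define $u_n\colon(S^d)^{\wedge n}\wedge S^e\to R$ by
$$u_n(b_1,\dots,b_n,x)=\theta(b_1,\theta(b_2,\dots,\theta(b_n,u(x))\dots)).$$
This map is $\lambda^n$-Lipschitz in $(b_1,\dots,b_n)$. The two relations above give $E(u_n\wedge1)\simeq v^n$.

Choose $j$ with $(4/3)^j\ge\lambda$. Write a sufficiently high suspension of $M$ as $M'=(S^e)^{\wedge j}\wedge M''$, where $M''$ is a suspension of $M$. Applying $E$ successively $j$ times gives a map
$$E_j\colon R^{\wedge j}\wedge M''\to M'.$$
The map $E_j(u_n^{\wedge j}\wedge1)$ is a composite of $j$ suspensions of $E(u_n\wedge1)$. It is therefore homotopic to $v^{jn}$.

Replace $E_j$, once and for all, by a homotopic map that is PL on $R^j\times M''$, with Lipschitz constant $c_0$. Then $v_{jn}=E_j(u_n^{\wedge j}\wedge1)$ is Lipschitz in the $S^d$-variables with constant $c_0\lambda^n\le c_0(4/3)^{jn}$. ∎

## 6. Constructing the contractions

Fix $g$ and $\kappa$ as in Section 5, and fix $j$, $M'$ and the maps $v_s$ as in Lemma 5.2. For real $x$, let $[x]\in S^1=[-1,1]/\{\pm1\}$ be its class, with $[x]=*$ when $|x|\ge1$. This extends to a homotopy equivalence from $\widehat{\mathbb R}=\mathbb R\cup\{\infty\}$ to $S^1$.

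Put $Y=S^1\wedge M'$. For a positive multiple $s$ of $j$, put
$$\Gamma=C^s,\qquad P=\widehat{\mathbb R}\times Z^s\times M',$$
where $\Gamma$ acts coordinatewise on $Z^s$. Define an invariant map $F_0\colon P\to Y$ by
$$F_0(x,z,y)=[x]\wedge v_s(\kappa(z_1),\dots,\kappa(z_s),y).\tag{6.1}$$

**Proposition 6.1.** *For every $\varepsilon>0$, the map $F_0$ has an $\varepsilon$-contraction when $s$ is large enough.*

*Proof.* We first extend $F_0$ from real numbers $x$ to functions $a\in\mathbb R^\Gamma$, with support in a cube of radius $O(s)$. We then find an admissible graph in $\mathbb R^\Gamma$ that has very short edges and stays outside this cube after adding any constant function.

**Step 1: the extension.** Let $\Gamma$ act on $\mathbb R^\Gamma$ by $(\gamma a)(u)=a(u+\gamma)$. Put
$$\Gamma_i=\{u\in\Gamma:u_1=\dots=u_i=0\},\qquad m_i(a)=\max_{u\in\Gamma_i}|a(u)|.$$
Thus $m_0(a)=\|a\|_\infty$ and $m_s(a)=|a(0)|$.

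For $1\le i\le s$, consider the function on $C$ given by
$$c\mapsto\max\{|a(u)|:u\in\Gamma_{i-1},\ u_i=c\}.$$
Its maximum is $m_{i-1}(a)$, and its value at $0$ is $m_i(a)$. Subtract its mean to obtain $\xi_i(a)\in U_0$. The map $\xi_i$ is $2$-Lipschitz for the maximum norms. It satisfies
$$m_{i-1}(a)-m_i(a)\le\max\xi_i(a)-\min\xi_i(a),\tag{6.2}$$
$$\xi_i(\gamma a)=\gamma_i\,\xi_i(a)\qquad\text{for }\gamma\in\Gamma_{i-1}.\tag{6.3}$$

Define $\Theta\colon\mathbb R^\Gamma\times Z^s\times M'\to Y$ by
$$\Theta(a,z,y)=[a(0)]\wedge v_s\big(g(z_1,\xi_1(a)),\dots,g(z_s,\xi_s(a)),y\big).$$
Suppose that $\Theta(a,z,y)\ne*$. Then $|a(0)|<1$, and $g(z_i,\xi_i(a))\neq*$ for every $i$. This has two consequences.

First, (G2) and (6.2) give $\|a\|_\infty<1+Ds$.

Second, $\Theta(\gamma a,\gamma z,y)=*$ for every $\gamma\ne0$. Indeed, let $i$ be the first index with $\gamma_i\ne0$. Then $\gamma\in\Gamma_{i-1}$, and (6.3) and (G3) give
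$$g(\gamma_iz_i,\xi_i(\gamma a))=g(\gamma_iz_i,\gamma_i\xi_i(a))=*.$$

Hence at most one of the values $\Theta(\gamma a,\gamma z,y)$, for $\gamma\in\Gamma$, differs from $*$. Together they define a continuous map to $\bigvee_\Gamma Y$. Let $\Psi(a,z,y)\in Y$ be its composite with the fold map. Then $\Psi$ is $\Gamma$-invariant, and
$$\Psi(a,z,y)=*\qquad\text{if }\|a\|_\infty\ge1+Ds.\tag{6.4}$$
If $a$ is the constant function $x$, then every $\xi_i(a)$ is zero, so $\Psi(a,z,y)=F_0(x,z,y)$.

**Step 2: the graph.** We use the character-sum argument behind the Hadamard lower bound in discrepancy theory. Let $\mathcal X$ be a set of representatives for the nontrivial complex characters of $\Gamma$ modulo conjugation. Then $|\mathcal X|\ge(p^s-1)/2$.

Realize the complete bipartite graph $K_{p,p}$ on the pairs $(\zeta,\nu)$, where $\zeta^p=1$ and $\nu\in\mathbb Z/2$ specifies the side. Let $Q$ be the box product of copies of $K_{p,p}$ indexed by $\mathcal X$. For $q=(\zeta_\chi,\nu_\chi)_{\chi\in\mathcal X}$, put
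$$\gamma q=(\chi(\gamma)\zeta_\chi,\nu_\chi)_\chi,\qquad|q|=\sum_\chi\nu_\chi,\qquad h_q(u)=\sum_\chi\operatorname{Re}\big(\zeta_\chi\chi(u)\big).$$
The graph $Q$ is admissible. We have $h_{\gamma q}=\gamma h_q$, and $\|h_q-h_{q'}\|_\infty\le2$ whenever $q\sim q'$.

The summands of $h_q$ are orthogonal to one another and to the constants, and each has mean square at least $1/2$. Set
$$\eta=\frac{2(1+Ds)}{\sqrt{p^s-1}}.$$
The maximum norm dominates the root mean square. So for every real $x$ and every $q$,
$$\|x+\eta h_q\|_\infty\ge\eta\sqrt{|\mathcal X|/2}\ge1+Ds.\tag{6.5}$$

**Step 3: the contraction.** Define
$$F(q,(x,z,y),\tau)=\Psi(x+\tau\eta h_q,\,z,\,y),$$
with $F=*$ at $x=\infty$. This map is invariant, and it is continuous by (6.4). It equals $F_0$ at $\tau=0$. It equals $*$ at $\tau=1$, by (6.4) and (6.5).

Replacing $q$ by a neighbour changes $a=x+\tau\eta h_q$ by at most $2\eta$ in the maximum norm. In each term $\Theta(\gamma a,\gamma z,y)$, the $S^1$-argument then moves by $O(\eta)$. By (G1) and Lemma 5.2, the $M'$-argument moves by $O((4/3)^s\eta)$. The implied constants do not depend on $s$. Since $4/3<\sqrt2\le\sqrt p$, we have
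$$(4/3)^s\eta\to0\qquad\text{as }s\to\infty.$$

The fixed map $S^1\times M'\to Y$ is uniformly continuous. So for large $s$, every term moves by at most $\varepsilon/2$. At most one term differs from $*$ before the change, and at most one after it. Hence $F$ moves by at most $\varepsilon$. ∎

## 7. Proofs of the main results

### Proof of Theorem C

We may assume that $\alpha$ sends the basepoint to a vertex of $G$. Replace $v$ by an iterate as in Lemma 5.1. Choose $n$ so large that $M'=\Sigma^{nd-1}M$ satisfies Lemmas 5.1 and 5.2. Put $T=\Sigma^{nd-2}M$, so that
$$Y=S^1\wedge M'=\Sigma^{nd}M=S^2\wedge T.$$
Let $\bar\alpha\colon S^2\wedge T_+\to NG$ be the pullback of $\alpha v^n\colon Y\to NG$.

The projection $S^2\wedge T_+\to S^2\wedge T$ has a homotopy section $\iota$, because $\Sigma(T_+)\simeq\Sigma T\vee S^1$. Lemma 4.1 gives an integer $n'\ge1$ and a map
$$\psi\colon Y\wedge S\to S^2\wedge T_+,\qquad S=S^{n'd},$$
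that is planar along $Y$ and satisfies $\bar\alpha\psi\simeq\alpha v^{n+n'}$.

Take $\varepsilon$ from Proposition 3.3. Then take $s$ from Proposition 6.1. It follows that $r\bar\alpha\psi(F_0\times1)$ is null-homotopic on
$$(P/\Gamma)\times S=\widehat{\mathbb R}\times\bar Z^s\times M'\times S.$$
By (6.1), this map factors through the smash product of the factors. There it is homotopic to
$$r\alpha v^{n+n'+s}\circ(1\wedge\kappa^{\wedge s}\wedge1_{M'}\wedge1_S).$$
By Lemma 2.1, this last map is null-homotopic. Precomposing with a suspension of the lift in Lemma 5.1 shows that $r\alpha v^{n+n'+2s}$ is null-homotopic. ∎

### Proof of Theorem A

We need the following consequence of known results.

**Lemma 7.1.** *Let $X$ be a simply connected finite complex that is not contractible. For some prime $p$, there are a $p$-torsion complex $M$, a map $v\colon\Sigma^dM\to M$ with $d\geq1$, and a map $f\colon M\to X$ such that $fv^n$ is essential for all $n$.*

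*Proof.* We first reduce to the case where $\pi_2X$ is finite. If it is infinite, let $X'\to X$ be the principal torus bundle classified by a basis of $H^2(X;\mathbb Z)$. Then $X'$ is simply connected, has the homotopy type of a finite complex, and has finite $\pi_2$. It is not contractible, since the classifying space of a nontrivial torus has unbounded homology. An essential map from a simply connected complex to $X'$ remains essential in $X$. So it suffices to treat $X'$.

*Case 1: $X$ is rationally nontrivial.* Let $l\ge3$ be least with $\pi_lX\otimes\mathbb Q\ne0$. Choose a map $i\colon S^l\to X$ that is nonzero in rational homology. Rational stable cohomotopy is rational cohomology, so some stable map $X\to S^l$ has nonzero degree on $i$. Let $p$ be an odd prime not dividing this degree.

Let $M_0=S^{2p}\cup_pe^{2p+1}$, and let $f_0\colon M_0\to S^3$ extend the element $\alpha_1\in\pi_{2p}S^3$ of order $p$. By Adams [A, §12], the map $f_0$ is nonzero in complex K-theory, and there is a stable map $v\colon\Sigma^{2p-2}M_0\to M_0$ that is a K-theory isomorphism. The source of $v$ has dimension $4p-1$ and its target is $(2p-1)$-connected, so $v$ exists unstably by the Freudenthal theorem.

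Put $f=i\circ\Sigma^{l-3}f_0$. Every $fv^n$ is then nonzero in K-theory.

*Case 2: $X$ is rationally trivial.* Then $X$ is the product of its localizations at primes. Choose $p$ with $X_{(p)}$ not contractible. Barthel, Heuts and Meier [BHM, Proposition 4.1] prove that a simply connected $p$-local finite complex is contractible if its rational homotopy groups vanish and its $v_h$-periodic homotopy groups vanish for all $h\ge1$.

So $v^{-1}\pi_*(X_{(p)};M)\neq0$ for some finite $p$-local complex $M$ of type $h\ge1$ with a $v_h$ self-map $v$. After suspending $M$, it is a $p$-torsion complex, and a nonzero element is represented by a map $f$ as required. ∎

Now suppose that a composite $X\xrightarrow{i}NG\xrightarrow{r}X$ is homotopic to the identity and that $X$ is not contractible. Take $M$, $v$ and $f$ from Lemma 7.1. Theorem C, applied to $\alpha=if$, shows that $fv^n\simeq r\alpha v^n$ is null-homotopic for large $n$. This is a contradiction.

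In particular, $N$ is not essentially surjective on homotopy categories, so the discrete homotopy hypothesis fails. ∎

For spheres, and hence for the disproof of the hypothesis, only Case 1 of Lemma 7.1 is needed.

### Proof of Corollary B

The space $NG$ is simply connected and has finitely many cells in each dimension. If its homology vanishes in all large degrees, then it is homotopy equivalent to a finite complex. By Theorem A it is then contractible. ∎
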